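\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\i}{\mathbf{i}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}

\title{The Complexity of Proper Sparse Fourier Recovery\\ in the Continuous Setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $x(t)=x^*(t)+g(t)$, where $x^*$ is a sum of $k$ tones with real frequencies and $g$ is arbitrary noise. If the frequencies are well separated, the algorithm of Price and Song returns $k$ tones that match $x$ to within a constant times the noise. Its running time is polylogarithmic in the bandwidth and the signal-to-noise ratio. The known efficient algorithms that need no separation return more tones, by a factor that grows with $k$ or with the precision.

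We show that some loss is unavoidable and that a constant factor is enough. Without separation, returning $k$ tones, or even $k+k^{0.99}$, is NP-hard, even if the noise may be amplified exponentially. On the other hand, we give a polynomial time algorithm that returns $O(k)$ tones with real frequencies and has error $O(1)$ times the noise on the middle $99\%$ of the sampled duration. Both constants are independent of the precision, the bandwidth, and the sizes of the coefficients. The lower bound also shows that computing the real Waring rank of a binary form is NP-hard.
\end{abstract}

\section{Introduction}

A sparse Fourier transform is meant to do two things. It should read only a small part of a signal, and it should describe the signal by a short list of frequencies. For discrete signals these come together~\cite{HIKP}. For continuous signals, whose frequencies can be arbitrarily close to each other, the first goal is now well understood. This paper is about the second.

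Formally, a signal is \emph{$k$-sparse} if it is a sum of at most $k$ \emph{tones},
\[
x^*(t)=\sum_{j=1}^k v_je^{2\pi\i f_jt},\qquad v_j\in\C,\quad f_j\in\R .
\]
We may sample $x=x^*+g$ anywhere in $[0,T]$, and we know that $|f_j|\le F$. Write $\|y\|_T^2=\frac1T\int_0^T|y|^2$. For a parameter $\delta\in(0,1)$, define the noise level
\[
\N^2:=\|g\|_T^2+\delta\|x^*\|_T^2 .
\]
We call an algorithm \emph{efficient} if it runs in time $\poly(k,\log(FT/\delta))$.

Price and Song~\cite{PS15} gave an efficient algorithm that returns a $k$-sparse $x'$ with $\|x'-x\|_T\lesssim\N$.\footnote{We write $f\lesssim g$ when $f\le Cg$ for an absolute constant $C$.} It needs the frequencies to be separated by about $(\log(1/\delta)+\log^2k)/T$. Chen, Kane, Price and Song~\cite{CKPS} removed the separation, but their output has $\poly(k,\log(1/\delta))$ tones. Later work has reduced the number of samples greatly. Yet the known algorithms that return $k$ tones, called \emph{proper} algorithms, take time exponential in $k$~\cite{CP19,CCSWb}. Can one drop the separation and keep the sparsity?

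\paragraph{Thought experiment: strings in unison}
Most piano keys strike three strings, tuned to within a fraction of a hertz of each other. A chord of five keys thus has about fifteen tones, and a one-second recording does not resolve them. We cannot hope to report the true fifteen frequencies. We can still ask for \emph{some} short list of tones that reproduces the recording. A better microphone should give a more faithful list, and it should not give a longer one. With known methods the list grows with the number of bits of precision.

Our first theorem shows that the list need not grow.

\begin{theorem}[Signal estimation with $O(k)$ tones]\label{thm:main}
Let $x=x^*+g$, where $x^*$ is $k$-sparse with arbitrary frequencies in $[-F,F]$, and let $\alpha\in(0,1/2]$. There is an algorithm that samples $x$ in $[0,T]$ and returns an $O(k/\alpha)$-sparse signal $x'$ such that, with probability $1-2^{-\Omega(k)}$,
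\begin{equation}\label{eq:main}
\frac1T\int_{\alpha T/2}^{T-\alpha T/2}|x'(t)-x(t)|^2\dd t\lesssim\frac{\N^2}{\alpha}.
\end{equation}
It takes $\poly(k,\log(1/\delta))\log(FT)$ samples and $\poly(k,1/\alpha,\log(FT/\delta))$ time.
\end{theorem}

Our second theorem shows that the constant in $O(k)$ cannot be $1$. So the theorem of~\cite{PS15} does not survive the removal of its separation hypothesis, unless $\mathrm{NP}=\mathrm{RP}$.

\begin{theorem}[Hardness of proper recovery]\label{thm:hard}
Fix $c\ge1$ and $\theta\in(0,1)$. Suppose a randomized algorithm uses $\poly(k,\log(FT/\delta))$ bit operations and, for every $x=x^*+g$ as above, returns with probability $2/3$ a $(k+k^{1-\theta})$-sparse $x'$ with
\[
\frac1T\int_{T/4}^{3T/4}|x'(t)-x(t)|^2\dd t\le2^{k^c}\N^2 .
\]
Then $\mathrm{NP}=\mathrm{RP}$. This remains true if $x$ is given explicitly as a sum of at most $2k$ tones.
\end{theorem}

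The algorithm takes its samples only to obtain some sparse approximation of $x^*$, using~\cite{CKPS}. The new part is a deterministic procedure that shortens any such approximation.

\begin{theorem}[Sparsification]\label{thm:sparsify}
Given an $m$-sparse signal $\wt x$ and parameters $k\le m$, $\alpha\in(0,1/2]$, $\delta\in(0,1)$, one can compute an $O(k/\alpha)$-sparse $x'$ such that, for every $k$-sparse $x^*$,
\[
\frac1T\int_{\alpha T/2}^{T-\alpha T/2}|x'(t)-\wt x(t)|^2\dd t\lesssim\frac1\alpha\left(\|\wt x-x^*\|_T^2+\delta\|\wt x\|_T^2\right).
\]
The algorithm is deterministic. Its time is polynomial in the input length, $1/\alpha$, and $\log(1/\delta)$.
\end{theorem}

The reduction behind Theorem~\ref{thm:hard} has an algebraic consequence. The \emph{real Waring rank} of a form of degree $n$ is the least number of $n$-th powers of real linear forms whose real span contains it. For forms in two variables, the complex analogue is computed in polynomial time by Sylvester's algorithm.

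\begin{corollary}\label{cor:waring}
Computing the real Waring rank of a binary form with rational coefficients is NP-hard.
\end{corollary}

\paragraph{Error guarantees.}
For fixed $\alpha$, the bound~\eqref{eq:main} is the $\ell_2/\ell_2$ guarantee of~\cite{PS15} with one difference: it omits a margin at each end of the duration. Equivalently, to describe a given interval we listen for $1\%$ longer. We do not know how to remove the margins while keeping $O(k)$ tones. Theorem~\ref{thm:hard} allows margins, so the two theorems concern the same problem.

\paragraph{Other factors.}
Theorem~\ref{thm:sparsify} takes no samples. Hence any interpolation algorithm with sparse output can replace~\cite{CKPS} in Theorem~\ref{thm:main}, and its sample complexity is preserved. We have not optimized the running time or the constants. The hard instances use exponentially small noise, so they say nothing about constant $\delta$. Whether $(1+\eps)k$ tones can be found efficiently remains open.

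\subsection{Comparison to Naive Methods}

\paragraph{Local expansions.}
One can locate the clusters of frequencies and expand the signal near each cluster in a fixed basis. The length of such an expansion grows with $\log(1/\delta)$. This happens even for a single tone, unless the basis happens to contain it.

\paragraph{Subspace methods.}
Prony's method and its relatives compute a polynomial that nearly annihilates the signal, and report its roots. Under noise and without separation, the corresponding frequencies need not be real. Dropping their imaginary parts is not a small change. A decaying exponential has one complex frequency, but at high precision it takes many real tones to imitate it. The question is then where those tones should go, and which of them can be shared.

\paragraph{Search over a net.}
Trying every $k$-tuple of frequencies from a fine net is proper but takes exponential time. Greedy selection and $\ell_1$ minimization are fast. Their standard analyses need incoherence or bounded coefficients, and clustered tones have neither.

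\subsection{Previous Work in Similar Settings}

The sample complexity of interpolation without a gap was reduced from the large polynomial of~\cite{CKPS} in a sequence of papers~\cite{CP19,SSWZ,Zha26,CCSWa,CCSWb}. The most recent, by Cai, Chen, Shao and Wang~\cite{CCSWb}, uses $\wt O(k)$ samples and time at constant accuracy and returns an expansion in a Haar--Fourier basis. It also gives a proper algorithm with running time $\wt O(k)^{O(k)}$.

The closest result on output size is by Li, Liu and Moitra~\cite{LLM}. They return $k\cdot\poly\log(k/\delta)$ tones, for signals with bounded coefficients, and they too measure the error on a slightly shortened interval. Theorem~\ref{thm:main} removes the logarithmic factors and the bound on the coefficients. Logarithmic factors in the precision also appear in the ranks of known Toeplitz and Hankel approximations~\cite{KLMMS,KMS}.

Sparse approximation is NP-hard when the dictionary is part of the input~\cite{Nat}. In Theorem~\ref{thm:hard} the dictionary is fixed, and it is the Fourier dictionary. Moitra~\cite{Moi} showed that close frequencies cannot be \emph{identified}; that obstacle is statistical and does not prevent fitting the signal.

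Several of our tools are borrowed. The function $\Phi$ below is a regularized Christoffel function, related to the ridge leverage scores of~\cite{AKMMVZ} and to the classical MUSIC spectrum. The division theorem is Skoda's~\cite{Sko}. Capping the coefficients of a covering program is standard~\cite{CFLP}. Encoding a numerical problem in the values of a low-degree polynomial is in the spirit of~\cite{GRS}.

\section{Algorithm Overview}

We work on the dual side. Write $\wt x=\sum_jv_je^{\i\xi_jt}$. The tones with frequencies in a set $Z$ approximate $\wt x$ exactly when $\sum_jv_jG(\xi_j)$ is small for every bandlimited function $G$ of unit norm that vanishes on $Z$. So we must choose $O(k)$ real zeros that force this. As a condition on $Z$ this is far from convex. The algorithm replaces it by a linear one.

\paragraph{Depth.}
Consider the short filters $u$ that reduce $\wt x$ to the level of the noise. For a \emph{complex} point $z$, we ask how large $|u(z)|$ can be for such a filter. If it must be as small as $e^{-D/2}$, we say that $z$ has depth $D$. The depth is computed by linear algebra. It records both where $\wt x$ has components and how loud they are, including components that look like decaying or growing exponentials.

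\paragraph{A covering program.}
A filter that vanishes at the true frequencies removes $x^*$. Using this we show that a point of depth $D$ must have many true frequencies near it, counted with a logarithmic weight, or else lie over an exceptional set of measure $O(k)$. The useful observation is that ``near'' can be taken to mean ``within distance $D$.'' The radius is then known to the algorithm, and the requirement is linear in the counting measure of the frequencies. This gives a linear program of value $O(k)$. Its constraints are unimodal functions on the line, so taking quantiles rounds it.

\paragraph{Getting an $\ell_2$ bound.}
The zeros we choose may be nowhere near the true ones. By Jensen's formula, however, any $G$ that vanishes on them is very small at every deep point. Skoda's theorem turns this pointwise information into an identity $G=\sum_ju_jH_j$, where the $u_j$ are filters that remove the signal and the $H_j$ are bounded. This is what we need. The quotients $H_j$ occupy slightly more time than $G$, which is the source of the margins.

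\paragraph{Hardness.}
When all frequencies are tiny, a signal is determined up to the noise by finitely many moments. Matching them with $k$ real tones means finding a real-rooted polynomial in a certain linear space. The cubic $A(s-1)^3+B(s+1)^3$ is real-rooted only if $AB=0$, so it acts as a Boolean variable. We place many such cubics side by side and couple them through one linear equation, which encodes \textsc{Partition}.

\section{Proof outline}

This section states the lemmas and derives Theorems~\ref{thm:main} and~\ref{thm:sparsify} from them. The remaining proofs are in the appendices.

\paragraph{Notation.}
Let $C_0\ge32$ be the absolute constant fixed in the proof of Lemma~\ref{lem:lp}. Put
\[
\sigma=2C_0+3,\qquad b=\sigma/\alpha,\qquad \tau=b-\sigma .
\]
Shift and rescale time so that the duration is $[-b,b]$. The interval in~\eqref{eq:main} becomes $[-\tau,\tau]$. We use angular frequencies, $\wt x(t)=\sum_{j=1}^mv_je^{\i\xi_jt}$, and unnormalized $L^2[-b,b]$ norms for signals. Assume $\wt x\ne0$. Let $\log_+=\max(\log,0)$ and $\sinc z=\sin z/z$.

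The Paley--Wiener space $\PW_a$ consists of the entire functions $G(z)=\int_{-a}^a\gamma(t)e^{\i zt}\dd t$ with $\gamma\in L^2$. Its norm is $\|G\|^2=\int_\R|G|^2=2\pi\|\gamma\|^2$. Filtering the signal is the operator
\[
\Gamma:\PW_1\to L^2[-b+1,b-1],\qquad(\Gamma u)(t)=\sum_{j=1}^mv_ju(\xi_j)e^{\i\xi_jt}.
\]
Fix a guess $\eps\ge\sqrt\delta\,\|\wt x\|$ for the noise. Call it \emph{valid} if $\|\wt x-x^*\|\le\eps$ for some $k$-sparse $x^*$. Set $\lambda=k/\eps^2$ and $\Lambda=\lceil\log(k/\delta)\rceil+20$. For $z\in\C$ define
\begin{equation}\label{eq:phi}
\Phi(z)=\sup_{0\ne u\in\PW_1}\frac{|u(z)|^2}{\|u\|^2+\lambda\|\Gamma u\|^2},\qquad D(z)=-\log\Phi(z).
\end{equation}
We call $D(z)$ the \emph{depth} of $z$.

\paragraph{Key Lemmas}
First, $\Phi$ is the total size of a family of filters that together let very little of the signal through.

\begin{lemma}\label{lem:filters}
The function $\Phi$ is continuous and $e^{-\Lambda}\le\Phi(z)\le e^{2|\Im z|}$. There are $u_1,u_2,\ldots\in\PW_1$ with $\sum_j|u_j(z)|^2=\Phi(z)$ for all $z$. If $\eps$ is valid, they satisfy $\sum_j\|\Gamma u_j\|^2\le2\eps^2$.
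\end{lemma}

Only points whose depth is large compared with their height will matter. They can be listed efficiently. For a square $Q\subset\C$, let $z_Q$ be its center, $s_Q$ its side, and $D_Q=D(z_Q)$.

\begin{lemma}\label{lem:squares}
In polynomial time one can compute a family $\Q$ of squares with $e^{-3\Lambda}/2\le s_Q\le1$ such that:
\begin{enumerate}
\item each $Q\in\Q$ has $D_Q\ge C_0(1+|\Im z_Q|)$, and $|D(z)-D_Q|\le1$ for $z\in Q$;
\item every $z$ outside these squares has $D(z)\le C_0(3+|\Im z|)$.
\end{enumerate}
\end{lemma}

Next we bound the depth in terms of the unknown true frequencies.

\begin{lemma}\label{lem:depth}
Let $\|\wt x-x^*\|\le\eps$, where $x^*$ is $k$-sparse with frequency set $Z^*$. There is an open set $\Omega\subset\R$ of measure at most $5\pi k$ with the following property. If $x_0\in\R\setminus\Omega$ and $R\ge1$, then at most $8R$ points of $Z^*$ lie at distance less than $4R$ from $x_0$, and
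\[
D(z)\le C_1R+2\sum_{\xi\in Z^*}\log_+\frac{R}{|z-\xi|}\qquad\text{whenever }|z-x_0|\le R.
\]
Here $C_1$ is an absolute constant that does not depend on $C_0$.
\end{lemma}

For $Q\in\Q$ and $\xi\in\R$, put
\[
d_Q(\xi)=s_Q+|\xi-z_Q|,\qquad\kappa_Q(\xi)=\min\Big(D_Q,\ \log_+\frac{D_Q}{d_Q(\xi)}\Big).
\]
Our linear program ranges over nonnegative measures $\rho$ on the finite set $\{\Re z_Q:Q\in\Q\}$:
\begin{equation}\label{eq:lp}
\text{minimize }\rho(\R)\qquad\text{subject to}\qquad\int\kappa_Q\dd\rho\ge D_Q\quad\text{for all }Q\in\Q .
\end{equation}

\begin{lemma}\label{lem:lp}
If $\eps$ is valid, then~\eqref{eq:lp} has value at most $C_3k$ for an absolute constant $C_3$.
\end{lemma}

\begin{lemma}\label{lem:round}
Given a feasible $\rho$ and an integer $M\ge1$, one can compute a set $Z$ of at most $(M+1)\rho(\R)$ distinct real numbers such that
\begin{equation}\label{eq:cover}
\sum_{\xi\in Z}\log_+\frac{D_Q}{|z-\xi|}\ge MD_Q\qquad\text{for all }Q\in\Q\text{ and }z\in Q .
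\end{equation}
\end{lemma}

The last step shows that any such set of frequencies will do.

\begin{lemma}\label{lem:error}
Let $\eps$ be valid, and let $Z$ satisfy~\eqref{eq:cover} with $M=\lceil2\tau+5\rceil$. Then the distance in $L^2[-\tau,\tau]$ from $\wt x$ to the span of $\{e^{\i\xi t}:\xi\in Z\}$ is $O(\sqrt b\,\eps)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
Try $\eps=2^j\sqrt\delta\|\wt x\|$ for $j=0,1,\ldots$, up to the first value that is at least $\|\wt x\|$. That last value is valid, as $x^*=0$ shows. Discard the guesses for which~\eqref{eq:lp} has value above $C_3k$. For each remaining guess, round the solution and project $\wt x$ onto the resulting tones in $L^2[-\tau,\tau]$. Return the best projection.

Every candidate has $O(Mk)=O(k/\alpha)$ tones. The smallest valid guess is not discarded, by Lemma~\ref{lem:lp}, and it satisfies $\eps^2\le4\|\wt x-x^*\|^2+\delta\|\wt x\|^2$ for every $k$-sparse $x^*$. Lemma~\ref{lem:error} bounds its squared error by $O(\eps^2/\alpha)$. Dividing by the length $2b$ gives the theorem. Numerical precision is discussed in Appendix~\ref{app:squares}.
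\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Theorem~1.1]{CKPS}, with $\poly(k,\log(1/\delta))\log(FT)$ samples and $\poly(k,\log(1/\delta))\log^2(FT)$ time one can find a $\poly(k,\log(1/\delta))$-sparse $\wt x$ such that $\|\wt x-x^*\|_T\lesssim\|g\|_T+\sqrt\delta\|x^*\|_T$ with probability $1-2^{-\Omega(k)}$. In that event $\|\wt x-x\|_T\lesssim\N$ and $\sqrt\delta\|\wt x\|_T\lesssim\N$. Apply Theorem~\ref{thm:sparsify} and the triangle inequality.
\end{proof}

The lower bound rests on the following statement about moments. Recall that \textsc{Partition} asks whether positive integers $w_1,\ldots,w_r$ admit signs with $\sum_j\pm w_j=0$. It is NP-complete.

\begin{lemma}\label{lem:moments}
From a \textsc{Partition} instance with $r\ge2$ integers and bit length $\ell$, one can compute in polynomial time a rational linear functional $L$ on the polynomials in $a$ of degree at most $n=5r$, and a number $\nu=2^{-\poly(\ell)}$, such that:
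\begin{enumerate}
\item if the answer is yes, then $L$ is a real combination of evaluations at $3r$ points of $[0,n]$, with weights of size at most $2^{\poly(\ell)}$;
\item if the answer is no, then every real polynomial $p$ of degree at most $3r$, with only real roots and with largest coefficient of modulus $1$, has $|L(a^lp)|>\nu$ for some $0\le l\le2r$.
\end{enumerate}
\end{lemma}

Appendix~\ref{app:lower} proves this lemma and deduces Theorem~\ref{thm:hard} and Corollary~\ref{cor:waring}.

\begin{thebibliography}{CCSW26b}\small
\bibitem[AKM+19]{AKMMVZ} H. Avron, M. Kapralov, C. Musco, C. Musco, A. Velingker, A. Zandieh. A universal sampling method for reconstructing signals with simple Fourier transforms. STOC 2019.
\bibitem[CCSW26a]{CCSWa} D. Cai, X. Chen, X. Shao, Y. Wang. Improved algorithms for learning Fourier-sparse signals. arXiv:2608.06385.
\bibitem[CCSW26b]{CCSWb} D. Cai, X. Chen, X. Shao, Y. Wang. Learning Fourier-sparse signals and multiband signals. arXiv:2609.02977.
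\bibitem[CFLP00]{CFLP} R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
\bibitem[CKPS16]{CKPS} X. Chen, D. Kane, E. Price, Z. Song. Fourier-sparse interpolation without a frequency gap. FOCS 2016. arXiv:1609.01361.
\bibitem[CP19]{CP19} X. Chen, E. Price. Active regression via linear-sample sparsification. COLT 2019.
\bibitem[GRS00]{GRS} O. Goldreich, R. Rubinfeld, M. Sudan. Learning polynomials with queries: the highly noisy case. SIAM J. Discrete Math. 13, 2000.
\bibitem[HIKP12]{HIKP} H. Hassanieh, P. Indyk, D. Katabi, E. Price. Nearly optimal sparse Fourier transform. STOC 2012.
\bibitem[KLM+23]{KLMMS} M. Kapralov, H. Lawrence, M. Makarov, C. Musco, K. Sheth. Toeplitz low-rank approximation with sublinear query complexity. SODA 2023.
\bibitem[KMS25]{KMS} M. Kapralov, C. Musco, K. Sheth. Sublinear time low-rank approximation of Hankel matrices. arXiv:2511.21418.
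\bibitem[LLM22]{LLM} J. Li, A. Liu, A. Moitra. Robust model selection and nearly-proper learning for GMMs. NeurIPS 2022.
\bibitem[Moi15]{Moi} A. Moitra. Super-resolution, extremal functions and the condition number of Vandermonde matrices. STOC 2015.
\bibitem[Nat95]{Nat} B. K. Natarajan. Sparse approximate solutions to linear systems. SIAM J. Comput. 24, 1995.
\bibitem[PS15]{PS15} E. Price, Z. Song. A robust sparse Fourier transform in the continuous setting. FOCS 2015.
\bibitem[Sko72]{Sko} H. Skoda. Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids. Ann. Sci. \'Ecole Norm. Sup. (4) 5, 1972.
\bibitem[SSWZ23]{SSWZ} Z. Song, B. Sun, O. Weinstein, R. Zhang. Quartic samples suffice for Fourier interpolation. FOCS 2023.
\bibitem[Zha26]{Zha26} R. Zhang. Optimal extrapolation bounds for sparse Fourier sums. arXiv:2607.10501.
\end{thebibliography}

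\appendix

\section{Notation and Definitions: Bandlimited Functions, Filters, Division}

We use the following standard facts. First, $|\sinc z|\le e^{|\Im z|}\min(1,1/|z|)$. Second,
\begin{equation}\label{eq:kernel}
\sup_{0\ne G\in\PW_a}\frac{|G(z)|^2}{\|G\|^2}=\frac1{2\pi}\int_{-a}^ae^{-2t\Im z}\dd t\ \in\ \Big[\frac a\pi,\ \frac a\pi e^{2a|\Im z|}\Big],
\end{equation}
and the value is $a/\pi$ for real $z$. Third, let $\mathrm dA$ be area measure. If $G$ is entire and the left side below is finite, then $G\in\PW_a$, by the mean value inequality and the Paley--Wiener theorem. For $G\in\PW_a$ with transform $\gamma$, Plancherel's theorem on horizontal lines gives
\begin{equation}\label{eq:bergman}
\int_\C|G(z)|^2e^{-2a|\Im z|}\dd A=2\pi\int_{-a}^a|\gamma(t)|^2\frac a{a^2-t^2}\dd t\ \ge\ \frac{\|G\|^2}a .
\end{equation}

For a signal $y$ on $[-b,b]$ and $u(z)=\int_{-1}^1\gamma(s)e^{\i zs}\dd s$, let $(\Gamma_yu)(t)=\int_{-1}^1y(t+s)\gamma(s)\dd s$ for $|t|\le b-1$. Then $\Gamma=\Gamma_{\wt x}$. If $y$ is $k$-sparse, then $\Gamma_y$ has rank at most $k$ and kills every $u$ that vanishes at the frequencies of $y$. For any $y$,
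\begin{equation}\label{eq:noise}
\|\Gamma_y\|_{\mathrm{HS}}^2\le\|y\|^2/\pi,\qquad\|\Gamma_yu\|^2\le\int_\R|u(\xi)|^2W_y(\xi)\dd\xi,
\end{equation}
where $W_y\ge0$ and $\int W_y=\|y\|^2$. For the second bound, extend $y$ by zero, write $y(t)=\int Y(\xi)e^{\i\xi t}\dd\xi$, and take $W_y=2\pi|Y|^2$.

The one deep result we cite is the one-variable case of Skoda's division theorem, with his exponent set to $2$. Its constant does not depend on the number of generators.

\begin{theorem}[{\cite[Th\'eor\`eme~1]{Sko}}]\label{thm:skoda}
Let $\varphi$ be subharmonic on a disc. Let $G,u_1,\ldots,u_r$ be holomorphic there, with $r\ge2$, and put $|u|^2=\sum_j|u_j|^2$. If $I=\int|G|^2|u|^{-6}e^{-\varphi}\dd A$ is finite, then there are holomorphic $H_1,\ldots,H_r$ with
\[
G=\sum_ju_jH_j,\qquad\int\sum_j|H_j|^2\,|u|^{-4}e^{-\varphi}\dd A\le2I .
\]
\end{theorem}

\section{Proofs of basic depth-related lemmas}\label{app:squares}

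\begin{proof}[Proof of Lemma~\ref{lem:filters}]
Take an orthonormal basis of $\PW_1$ consisting of right singular vectors of $\Gamma$, with singular values $\varsigma_1\ge\varsigma_2\ge\cdots$. At most $m$ of these are nonzero. Let $u_j$ be the $j$-th vector divided by $(1+\lambda\varsigma_j^2)^{1/2}$. The $u_j$ are an orthonormal basis for the norm in the denominator of~\eqref{eq:phi}, so $\Phi=\sum_j|u_j|^2$. This differs from~\eqref{eq:kernel} in finitely many terms, so it is continuous.

The upper bound follows from~\eqref{eq:kernel}. By~\eqref{eq:noise}, $\lambda\varsigma_1^2\le k/(\pi\delta)$. Hence $\Phi\ge1/(\pi+k/\delta)\ge e^{-\Lambda}$.

If $\eps$ is valid, then $\Gamma=\Gamma_{x^*}+\Gamma_{\wt x-x^*}$, and the first term has rank at most $k$. So $\sum_{j>k}\varsigma_j^2\le\eps^2/\pi$, and
\[
\sum_j\|\Gamma u_j\|^2=\sum_j\frac{\varsigma_j^2}{1+\lambda\varsigma_j^2}\le\frac k\lambda+\frac{\eps^2}\pi\le2\eps^2.\qedhere
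\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:squares}]
If $|\Im z|\ge\Lambda$, then $D(z)\le\Lambda\le|\Im z|$. Next suppose $|\Re z-\xi_j|\ge m^2$ for every $j$. Consider
\[
u(w)=\sinc\Big(\frac{w-z}2\Big)\prod_{j=1}^m\left[\frac{w-\xi_j}{z-\xi_j}\,\sinc\Big(\frac{w-z}{2m}\Big)\right].
\]
It has exponential type at most $1$, $u(z)=1$, and $u(\xi_j)=0$ for all $j$. For real $w$, each bracket is at most
\[
\Big(1+\frac{|w-z|}{m^2}\Big)\min\Big(1,\frac{2m}{|w-z|}\Big)e^{|\Im z|/2m}\le\Big(1+\frac2m\Big)e^{|\Im z|/2m}.
\]
So $u\in\PW_1$, $\|u\|^2\le8e^4e^{2|\Im z|}$, and $\Gamma u=0$. This gives $D(z)\le7+2|\Im z|$. In both cases item~2 holds.

The remaining points are covered by $O(m^3\Lambda)$ unit squares whose centers have $|\Im z_0|\le\Lambda+1$. Fix one. The $\ell_2$-valued entire function $\mathbf u=(u_j)$ has norm at least $e^{-\Lambda/2}$ everywhere, and at most $e^{\Lambda+5}$ on $|z-z_0|\le4$. Let $\mathbf p$ be its Taylor polynomial at $z_0$ of degree $d=3\Lambda$. By Cauchy's estimates, $\|\mathbf u-\mathbf p\|\le\|\mathbf u\|/100$ on the square. Now $\|\mathbf p(z)\|^2$ is a positive semidefinite form in $1,z,\ldots,z^d$. So it equals $\sum_l|P_l(z)|^2$ for at most $d+1$ nonzero scalar polynomials $P_l$ of degree at most $d$. Let $\Sigma$ be the set of all their roots, so $|\Sigma|\le d(d+1)$.

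Split the square into quarters recursively. Stop at a square $Q$ as soon as $s_Q\le\dist(Q,\Sigma)/(100d)$ or $s_Q\le e^{-3\Lambda}$. There are $O(\Lambda)$ levels, and $O(d^2|\Sigma|)$ squares are split at each level.

If the first rule stops us, the gradient of each $\log|P_l|$ is at most $d/\dist(Q,\Sigma)$ on $Q$. So $\log\|\mathbf p\|^2$ varies by at most $0.03$ on $Q$. If the second rule stops us, $\mathbf u$ moves by at most $e^{-\Lambda/2}/100$ on $Q$, again by Cauchy's estimates. Either way $D$ varies by less than $1$ on $Q$. Let $\Q$ consist of the final squares with $D_Q\ge C_0(1+|\Im z_Q|)$. On the other final squares item~2 holds.

It remains to compute the Taylor coefficients. Let $J:\PW_1\to\C^m$ be evaluation at $\xi_1,\ldots,\xi_m$. Then $\Gamma^*\Gamma=J^*HJ$, where $H$ is the Gram matrix of the functions $v_je^{\i\xi_jt}$ on $[-b+1,b-1]$. The function $\sum_ju_j(z)\overline{u_j(w)}$ is the kernel of
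\[
(I+\lambda\Gamma^*\Gamma)^{-1}=I-\lambda J^*(I+\lambda HJJ^*)^{-1}HJ .
\]
The identity has kernel $\sinc(z-\bar w)/\pi$. So this is an explicit expression in $\sinc$ functions and one $m\times m$ inverse. Its Taylor coefficients give the Hermitian form $\|\mathbf p\|^2$, and a Cholesky factorization gives the $P_l$.
\end{proof}

\paragraph{Precision.}
Polynomially many bits suffice throughout. The inverse above has norm at most $1+\lambda\|H\|\|JJ^*\|$. Since $\Phi\ge e^{-\Lambda}$, the form $\|\mathbf p\|^2$ may be replaced by a positive definite rational form within $e^{-O(\Lambda)}$ of it. The roots near the square are needed only to accuracy $e^{-O(\Lambda)}$. An additive error of $1/\poly(k)$ in the entries of~\eqref{eq:lp} changes only constants. Finally, the frequencies produced by Lemma~\ref{lem:round} are at least $2^{-\poly}$ apart. Their Gram matrix therefore has condition number $2^{\poly}$, by the coefficient bound in \cite[Section~2]{CKPS}. This also covers the least squares step.

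\section{Proofs for the covering program}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
Let $\mathcal H$ be the subspace of $\PW_{1/2}$ that vanishes on $Z^*$. It has codimension at most $k$. Let $\Phi^*(x)=\sup_{u\in\mathcal H}|u(x)|^2/\|u\|^2$. By~\eqref{eq:kernel}, for real $x$ the difference $\frac1{2\pi}-\Phi^*(x)$ is the sum of squares of an orthonormal basis of $\mathcal H^\perp$. Its integral is therefore at most $k$. Let $W=W_{\wt x-x^*}$ as in~\eqref{eq:noise}, so that $\lambda\int W\le k$. Define
\[
\Omega=\Big\{x:\Phi^*(x)<\frac1{4\pi}\Big\}\cup\Big\{x:\lambda\int\frac{W(\xi)}{1+(\xi-x)^2}\dd\xi>1\Big\}.
\]
This set is open. By Markov's inequality its measure is at most $4\pi k+\pi k$.

Let $x_0\notin\Omega$. There is $h_0\in\mathcal H$ with $h_0(x_0)=1$ and $\|h_0\|^2\le4\pi$. By~\eqref{eq:kernel}, $|h_0(w)|\le\sqrt2e^{|\Im w|/2}$. Let $Y$ be the multiset of zeros of $h_0$ in the open disc $\Delta$ of radius $4R$ about $x_0$. Jensen's formula on the disc of radius $8R$ gives $|Y|\le8R$. Since $Z^*\cap\Delta\subset Y$, this proves the first claim.

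The function $h_0$ may have zeros near $z$ that are not in $Z^*$. We divide them out. Put
\[
h(w)=h_0(w)\prod_{\omega\in Y}\frac R{w-\omega},\qquad h_1(w)=h(w)\prod_{\xi\in Z^*\cap\Delta}\frac{w-\xi}R .
\]
Both functions are entire, and $h_1$ vanishes on $Z^*$. For $|w-x_0|\ge5R$, both are at most $|h_0(w)|$ in modulus. By the maximum principle, both are at most $\sqrt2e^{5R/2}$ on $|w-x_0|\le5R$, and hence on the whole real line.

The function $h$ has no zeros in $\Delta$, and $|h(x_0)|\ge4^{-8R}$. So $\log(\sqrt2e^{5R/2}/|h|)$ is a nonnegative harmonic function on $\Delta$ whose value at $x_0$ is $O(R)$. Harnack's inequality gives $|h(z)|\ge e^{-O(R)}$ for $|z-x_0|\le R$. Thus
\[
|h_1(z)|\ge e^{-O(R)}\prod_{\xi\in Z^*}\min\Big(1,\frac{|z-\xi|}R\Big).
\]

Now take $u(w)=h_1(w)\sinc\big((w-x_0)/2R\big)$. Then $u\in\PW_1$ and $|u(z)|\ge|h_1(z)|/2$. On the real line, $|u(\xi)|^2\le e^{O(R)}/(1+(\xi-x_0)^2)$. Since $u$ vanishes on $Z^*$, we have $\Gamma u=\Gamma_{\wt x-x^*}u$. By~\eqref{eq:noise} and $x_0\notin\Omega$,
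\[
\|u\|^2+\lambda\|\Gamma u\|^2\le e^{O(R)}\int\frac{1+\lambda W(\xi)}{1+(\xi-x_0)^2}\dd\xi\le e^{O(R)} .
\]
Substituting $u$ in~\eqref{eq:phi} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
We may assume $\Q\ne\emptyset$. Take $Z^*$ and $\Omega$ from Lemma~\ref{lem:depth}. For $\xi\in\R$, let $\xi'$ be the nearest point of $\{\Re z_Q:Q\in\Q\}$. For every $Q\in\Q$ we have $|\xi'-\xi|\le|\xi-z_Q|$, so
\begin{equation}\label{eq:move}
d_Q(\xi')\le2d_Q(\xi).
\end{equation}

Fix $Q\in\Q$. Let $x_0$ be a point of $\R\setminus\Omega$ nearest to $z_Q$, and let $R=1+|z_Q-x_0|$. Lemma~\ref{lem:depth} applies to every $z\in Q$, and we average it over $Q$. At most $8R$ of the points $\xi\in Z^*$ contribute. For each of them,
\[
\log_+\frac R{|z-\xi|}\le\log_+\frac R{d_Q(\xi')}+\log_+\frac{2d_Q(\xi)}{|z-\xi|},
\]
and the last term has average $O(1)$ over $z\in Q$. As $D\ge D_Q-1$ on $Q$, we get
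\begin{equation}\label{eq:avg}
D_Q\le C_2R+2\sum_{\xi\in Z^*}\log_+\frac R{d_Q(\xi')}
\end{equation}
for an absolute constant $C_2\ge2$ that does not depend on $C_0$. We now fix $C_0=16C_2$.

Let $\rho$ be the image under $\xi\mapsto\xi'$ of the measure
\[
4\sum_{\xi\in Z^*}\delta_\xi+8C_2\,\mathbf 1_\Omega(\xi)\dd\xi .
\]
Its mass is $O(k)$. We check the constraint for $Q$ in two cases.

(I) $C_2R\le D_Q/2$. Then $R\le D_Q$, and~\eqref{eq:avg} gives $\sum_{\xi\in Z^*}\log_+(D_Q/d_Q(\xi'))\ge D_Q/4$. This stays true when each term is capped at $D_Q$. So the first part of $\rho$ satisfies the constraint.

(II) $C_2R>D_Q/2$. Recall that $1+|\Im z_Q|\le D_Q/(16C_2)$. Hence
\[
\dist(\Re z_Q,\R\setminus\Omega)\ge R-1-|\Im z_Q|>\frac{D_Q}{16C_2}.
\]
So $\Omega$ contains the interval of radius $D_Q/(16C_2)$ about $\Re z_Q$. For $\xi$ in this interval, $d_Q(\xi)\le D_Q/8$. By~\eqref{eq:move}, $\kappa_Q(\xi')\ge\log4>1$. The interval has length $D_Q/(8C_2)$, so the second part of $\rho$ satisfies the constraint.
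\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $Z_0$ be the multiset that has $\lfloor(M+1)\rho((-\infty,t])\rfloor$ points in $(-\infty,t]$, for every $t$. Any interval $I$ contains at least $(M+1)\rho(I)-1$ of its points. The function $\kappa_Q$ takes values in $[0,D_Q]$, and its superlevel sets are intervals. Integrating over the levels,
\[
\sum_{\xi\in Z_0}\kappa_Q(\xi)\ge(M+1)\int\kappa_Q\dd\rho-D_Q\ge MD_Q .
\]
Let $s$ be the smallest side of a square in $\Q$. Move the points of $Z_0$, each by at most $s/4$, to distinct points of a grid of spacing $s/(8|Z_0|)$. Call the result $Z$. If $\xi$ moves to $\hat\xi$ and $z\in Q$, then $|z-\hat\xi|\le|\xi-z_Q|+s_Q/\sqrt2+s/4\le d_Q(\xi)$. This gives~\eqref{eq:cover}.
\end{proof}

\section{Proof for converting~\eqref{eq:cover} into an $\ell_2$ bound}

\begin{proof}[Proof of Lemma~\ref{lem:error}]
For $G\in\PW_b$ with transform $\gamma$, put $\mathcal L(G)=\sum_{l=1}^mv_lG(\xi_l)=\int\wt x\gamma$. By duality it suffices to show that
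\[
|\mathcal L(G)|\lesssim\sqrt b\,\eps\|G\|\qquad\text{for every }G\in\PW_\tau\text{ that vanishes on }Z.
\]
Fix such a $G$, and let $\beta=\tau+2C_0$.

\emph{Step 1: $G$ is small at deep points.} We claim that
\begin{equation}\label{eq:I}
I:=\int_\C|G|^2\,\Phi^{-3}e^{-2\beta|\Im z|}\dd A\lesssim\|G\|^2 .
\end{equation}
Let $\mathrm d\mu=|G|^2e^{-2(\tau+1)|\Im z|}\dd A$. By the identity in~\eqref{eq:bergman} with $a=\tau+1$, we have $\mu(\C)\le\|G\|^2$. Outside the squares of $\Q$, Lemma~\ref{lem:squares} gives $\Phi^{-3}\lesssim e^{3C_0|\Im z|}$. So that region contributes $O(\mu(\C))$ to $I$.

Now let $z\in Q\in\Q$. Jensen's formula and~\eqref{eq:cover} give
\[
|G(z)|\le e^{-MD_Q}\max_{|w-z|=D_Q}|G(w)| .
\]
Bound $|G(w)|^2$ by its mean over the unit disc about $w$. These discs lie within distance $2D_Q$ of $z$, and within distance $2D_Q$ of the real axis. Therefore
\[
\max_{|w-z|=D_Q}|G(w)|^2\le e^{4(\tau+1)D_Q}\,\mu\{w:|w-z|\le2D_Q\}\le e^{(4\tau+6)D_Q}\int e^{-|w-z|}\dd\mu(w).
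\]
Also $\Phi(z)^{-3}\le e^{3D_Q+3}$, and $2M\ge4\tau+9$. So the integrand of $I$ at $z$ is $O\big(\int e^{-|w-z|}\dd\mu(w)\big)$. Integrating over $z$ gives $O(\mu(\C))$, which proves~\eqref{eq:I}.

\emph{Step 2: division.} Take the $u_j$ of Lemma~\ref{lem:filters}. The function $\Phi$ is continuous and positive. By Dini's theorem, on any closed disc there is an $r\ge2$ with $\Phi/2\le\sum_{j\le r}|u_j|^2\le\Phi$. Apply Theorem~\ref{thm:skoda} on that disc with $\varphi=2\beta|\Im z|$. We obtain holomorphic $H_1,\ldots,H_r$ on the disc with
\begin{equation}\label{eq:div}
G=\sum_ju_jH_j,\qquad\int\sum_j|H_j|^2\,\Phi^{-2}e^{-2\beta|\Im z|}\dd A\le16I .
\end{equation}
Let the disc grow to $\C$ and pass to a weakly convergent subsequence of the $\ell_2$-valued functions $(H_j)$. By the mean value property they converge weakly in $\ell_2$ at each point. So the limit consists of entire functions that satisfy~\eqref{eq:div} on $\C$.

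Since $\Phi^{-2}\ge e^{-4|\Im z|}$, \eqref{eq:bergman} shows that each $H_j$ lies in $\PW_{\beta+2}$. Note that $\beta+2=b-1$. Moreover
\[
\sum_j\|H_j\|^2\le16\,b\,I\lesssim b\|G\|^2 .
\]

\emph{Step 3: the filters remove the signal.} Let $\gamma_j$ be the transform of $H_j$. It is supported on $[-b+1,b-1]$, so
\[
\mathcal L(u_jH_j)=\sum_lv_lu_j(\xi_l)H_j(\xi_l)=\int(\Gamma u_j)\,\gamma_j .
\]
The functional $\mathcal L$ involves only finitely many point values, so we may apply it to~\eqref{eq:div} term by term. By Cauchy--Schwarz and Lemma~\ref{lem:filters},
\[
|\mathcal L(G)|\le\Big(\sum_j\|\Gamma u_j\|^2\Big)^{1/2}\Big(\sum_j\|\gamma_j\|^2\Big)^{1/2}\lesssim\eps\sqrt b\,\|G\|.\qedhere
\]
\end{proof}

\section{Lower Bound}\label{app:lower}

This section has its own notation. We start with a robust form of the cubic gadget.

\begin{lemma}\label{lem:cubic}
Let $A,B\in\R$ and $c(s)=A(s-1)^3+B(s+1)^3$. If a polynomial $p$ with only real roots satisfies $|p(s)-c(s)|\le E$ for all complex $|s|\le3$, then $\min(|A|,|B|)\lesssim E$.
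\end{lemma}

\begin{proof}
By symmetry assume $0<|B|\le|A|$. Let $t\in[-1,1]$ be the real cube root of $-B/A$, and let $\omega=e^{2\pi\i/3}$. Then $s_0=(1+t\omega)/(1-t\omega)$ is a root of $c$. Since $|1-t\omega|^2=1+t+t^2\in[3/4,3]$, we have $|s_0|<3$ and $|\Im s_0|=\sqrt3|t|/(1+t+t^2)\ge|t|/2$.

The modulus of a real-rooted polynomial is nondecreasing as one moves vertically away from the real axis. So on the segment from $\Re s_0$ to $s_0$ we have $|p|\le|p(s_0)|\le E$, and hence $|c|\le2E$. Lagrange interpolation at four equally spaced points of the segment gives $8|A|=|c(-1)|\lesssim E/|t|^3$. Thus $|B|=|A||t|^3\lesssim E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
\emph{Construction.} Let $W=\sum_jw_j$ and $\gamma=1/(CW)$ for a large integer constant $C$. Define
\[
P_1(s)=s^3+(3-\gamma^2)s,\qquad P_2(s)=3s^2+1-\gamma^2,\qquad q(s)=s^3-\gamma^2s .
\]
For any $c_0$ and $c$,
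\begin{equation}\label{eq:pencil}
c_0P_1(s)+cP_2(s)=\frac{c_0-c}2\,q(s-1)+\frac{c_0+c}2\,q(s+1).
\end{equation}
Let $h=2^{-\poly(\ell)}$ be chosen below, and put $h_j=hw_j(j^2+1)/3$. Define the monic polynomials
\[
U(a)=\prod_{j=1}^rh_j^3P_1\Big(\frac{a-j}{h_j}\Big),\qquad V(a)=(a^2+1)\prod_{j=1}^r\frac{h_j^2}3P_2\Big(\frac{a-j}{h_j}\Big),
\]
of degrees $3r$ and $2r+2$. They are coprime for small $h$, because $P_1$ and $P_2$ are coprime and different clusters of roots are far apart. Let $L(G)$ be the coefficient of $a^{2r+1}$ in $GU^{-1}\bmod V$.

Let $\deg p\le3r$ and $\bar p=pU^{-1}\bmod V$. Taking $l=0,1,\ldots,2r$ in turn, the equations $L(a^lp)=0$ say that the coefficients of $a^{2r+1},a^{2r},\ldots,a$ in $\bar p$ vanish. So they all hold exactly when
\begin{equation}\label{eq:apolar}
p=c_0U+hSV,\qquad c_0\text{ a constant},\quad\deg S\le r-2 .
\end{equation}
Let $N(a)=\prod_{j=1}^r(a-j)$ and $c_j=S(j)/(w_jN'(j))$ for $1\le j\le r$. By Lagrange interpolation, $S\mapsto(c_1,\ldots,c_r)$ is a bijection from the polynomials of degree at most $r-2$ onto the solutions of
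\begin{equation}\label{eq:partition}
\sum_{j=1}^rw_jc_j=0 .
\end{equation}
Put $\mu=\max_{0\le j\le r}|c_j|$. The coefficients of $S$ are at most $K_0\mu$, where $K_0=2^{\poly(\ell)}$ does not depend on $h$.

Substitute $a=j+h_js$ with $|s|\le3$. Up to a relative error $O(K_0h)$, the factors with index other than $j$ contribute $N'(j)^3$ to $U$ and $N'(j)^2$ to $V$. So, after enlarging $K_0$, every $p$ of the form~\eqref{eq:apolar} satisfies
\begin{equation}\label{eq:local}
\left|\frac{p(j+h_js)}{h_j^3N'(j)^3}-c_0P_1(s)-c_jP_2(s)\right|\le K_0h\mu\qquad(|s|\le3).
\end{equation}
Fix $h$ so that $K_0h\le\gamma^3/4$.

\emph{Yes instances.} Take $c_0=1$ and signs $c_j=\pm1$ that satisfy~\eqref{eq:partition}, and let $p$ be given by~\eqref{eq:apolar}. By~\eqref{eq:pencil}, the $j$-th local cubic is $q(s+c_j)$. At the points $-2\gamma,-\gamma/2,\gamma/2,2\gamma$, the values of $q$ alternate in sign and have modulus at least $3\gamma^3/8$. By~\eqref{eq:local}, $p$ has three distinct real roots near each $j$. Thus $p$ has degree $3r$, with simple roots $a_1,\ldots,a_{3r}\in[0,n]$.

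The functional $L$ kills every multiple of $p$ of degree at most $n$. Reducing modulo $p$ and interpolating gives $L(G)=\sum_jv_jG(a_j)$ for $\deg G\le n$, where $v_j$ is the value of $L$ on the $j$-th Lagrange polynomial. The coefficients of $p$ are rationals of polynomial length, so its roots are $2^{-\poly(\ell)}$ apart. Hence $|v_j|\le2^{\poly(\ell)}$.

\emph{No instances.} Suppose $p$ is as in item~2 but $|L(a^lp)|\le\nu$ for all $0\le l\le2r$. These linear forms have rational coefficients of polynomial length. So $p$ is within $2^{\poly(\ell)}\nu$ of a real polynomial of the form~\eqref{eq:apolar}. For small $\nu$, that polynomial has $\mu\ge2^{-\poly(\ell)}$.

Choose $\nu=2^{-\poly(\ell)}$ so small that replacing this polynomial by $p$ changes the left side of~\eqref{eq:local} by at most $\gamma^2\mu$. By~\eqref{eq:pencil}, the real-rooted polynomial $p(j+h_js)/(h_j^3N'(j)^3)$ is then within $O(\gamma^2\mu)$ of
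\[
\frac{c_0-c_j}2(s-1)^3+\frac{c_0+c_j}2(s+1)^3
\]
on $|s|\le3$. Lemma~\ref{lem:cubic} gives $\big||c_j|-|c_0|\big|\lesssim\gamma^2\mu$ for every $j$. In particular $|c_0|\ge\mu/2$, and no $c_j$ is zero. By~\eqref{eq:partition},
\[
\Big|\sum_jw_j\operatorname{sign}(c_j)\Big|\lesssim\gamma^2W .
\]
For large $C$ the left side is an integer smaller than $1$, so it is zero. This contradicts the answer being no.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:waring}]
Consider the form $\sum_j\binom njL(a^j)X^{n-j}Y^j$, that is, $L\big((X+aY)^n\big)$. In a yes instance it is a real combination of $3r$ powers $(X+a_jY)^n$. Conversely, suppose it has real rank at most $3r$. Then $L$ is a combination of at most $3r$ functionals, each of which is evaluation at a real point or the coefficient of $a^n$. Let $p$ be the product of the linear factors at those real points. Then $L(a^lp)=0$ for $l\le2r$; if the coefficient of $a^n$ is used, this holds because $\deg p<3r$. By item~2 of Lemma~\ref{lem:moments}, the answer is yes.
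\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $L$, $n=5r$ and $\nu$ from Lemma~\ref{lem:moments}. Let the duration be $[-1,1]$, and use angular frequencies. Put $B=\lceil(3r)^{1/\theta}\rceil$ and $k=3rB$, so that $k^{1-\theta}<B$. Below, $K$ denotes quantities of size $2^{\poly(\ell)}$ that do not depend on the parameter $\eta=2^{-\poly(\ell)}$, which is chosen last. Let $\Omega$ be about $\eta^{-n-1}$. We take $\eta$ and $\Omega$ to be rational multiples of $2\pi$.

By interpolation, compute rationals $y_0,\ldots,y_n$ with $L(G)=\sum_jy_jG(j)$ for $\deg G\le n$. Define
\[
x_0(t)=\sum_{j=0}^ny_je^{\i\eta jt},\qquad x(t)=\sum_{b=1}^Be^{\i b\Omega t}x_0(t).
\]
The signal $x$ has at most $(5r+1)B\le2k$ tones and can be evaluated to any precision in polynomial time. Run the assumed algorithm on $x$ with $\delta=\eta^{2n+2}$ and bandlimit $(B+1)\Omega$. This takes time $\poly(\ell)$.

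\emph{Yes instances.} Let $x_0^*(t)=\sum_{j=1}^{3r}v_je^{\i\eta a_jt}$, with the points and weights of item~1. The Taylor series of $x_0$ and $x_0^*$ agree up to order $n$. So $|x_0-x_0^*|\le K\eta^{n+1}$ on $[-1,1]$. The signal $x^*=\sum_be^{\i b\Omega t}x_0^*$ is $k$-sparse, and the decomposition $x=x^*+g$ has $\N\le K\eta^{n+1}$. The factor $2^{k^c}$ is also of size $K$. So for small $\eta$, with probability $2/3$ the algorithm returns an $x'$ with fewer than $B(3r+1)$ tones and
\begin{equation}\label{eq:close}
\|x'-x\|_{L^2[-1/2,1/2]}\le\eta^{n+1/2}/2 .
\end{equation}

\emph{No instances.} We show that no $x'$ with fewer than $B(3r+1)$ tones is within $\eta^{n+1/2}$ of $x$ in this norm. Suppose one is. For some $b$, at most $3r$ of its frequencies lie in $[b\Omega-\Omega/2,\,b\Omega+\Omega/2)$. Multiply both signals by $e^{-\i b\Omega t}$, so that this band is centered at $0$. Call the frequencies of $x'$ in the band \emph{near} and the others \emph{far}. There are at most $2k$ far frequencies, each of modulus at least $\Omega/2$.

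Let $p$ be the polynomial whose roots are the numbers $\xi/\eta$ for near $\xi$, scaled so that its largest coefficient has modulus $1$. Put $d=n+2k+1$. For $0\le l\le2r$ define
\[
G_l(z)=(z/\eta)^l\,p(z/\eta)\,\Psi(z),\qquad\Psi(z)=\sinc\Big(\frac z{2d}\Big)^d\prod_{\xi\text{ far}}\Big(1-\frac z\xi\Big).
\]
For real $z$ we have $|G_l(z)|\le K\eta^{-n}/(1+|z|)$. So $G_l\in\PW_{1/2}$ and $\|G_l\|\le K\eta^{-n}$. Let $\gamma_l$ be its transform. Since $G_l$ vanishes at every frequency of $x'$,
\[
\Big|\int x\gamma_l\Big|=\Big|\int(x-x')\gamma_l\Big|\le K\eta^{1/2}.
\]
We now evaluate the left side tone by tone. The tones of $x$ in the other bands contribute at most $K\eta^{-n}/\Omega\le K\eta$. We have $\Psi(\eta j)=1+O(K\eta)$ for $0\le j\le n$. So the central band contributes
\[
\sum_jy_j\,j^lp(j)\,\Psi(\eta j)=L(a^lp)+O(K\eta).
\]
Hence $|L(a^lp)|\le K\eta^{1/2}$ for every $l\le2r$. For small $\eta$ this is at most $\nu$, contradicting item~2 of Lemma~\ref{lem:moments}.

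The norm in~\eqref{eq:close} has a closed form and can be computed to any precision in polynomial time. Accept if the output has fewer than $B(3r+1)$ tones and this norm is numerically below $\frac34\eta^{n+1/2}$. This accepts yes instances with probability $2/3$ and never accepts no instances. So $\textsc{Partition}\in\mathrm{RP}$.
\end{proof}

\begin{algorithm}[h]
\caption{Sparse Fourier recovery with $O(k)$ tones}
\begin{algorithmic}[1]
\Procedure{$\mathsf{FewToneRecovery}$}{$x,k,F,T,\delta,\alpha$}
\State $\wt x\gets$ the output of the interpolation algorithm of~\cite{CKPS} on $x$
\State \Return $\mathsf{Sparsify}(\wt x,k,\delta,\alpha)$
\EndProcedure
\Procedure{$\mathsf{Sparsify}$}{$\wt x,k,\delta,\alpha$}
\State Rescale the duration to $[-b,b]$ and set $M\gets\lceil2\tau+5\rceil$
\For{$\eps=2^j\sqrt\delta\|\wt x\|$, $j=0,1,\ldots,\lceil\frac12\log_2(1/\delta)\rceil$}
\State Compute the squares $\Q$ and their depths $D_Q$ \Comment{Lemma~\ref{lem:squares}}
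\State $\rho\gets$ an optimal solution of~\eqref{eq:lp}
\If{$\rho(\R)\le C_3k$}
\State $Z\gets$ the quantiles of $(M+1)\rho$, made distinct \Comment{Lemma~\ref{lem:round}}
\State $x_\eps\gets$ the projection of $\wt x$ onto $\operatorname{span}\{e^{\i\xi t}:\xi\in Z\}$ in $L^2[-\tau,\tau]$
\EndIf
\EndFor
\State \Return the $x_\eps$ closest to $\wt x$ in $L^2[-\tau,\tau]$, in the original time scale
\EndProcedure
\end{algorithmic}
\end{algorithm}

\end{document}
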